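\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bx}{\hfill$\square$\vspace{.4cm}}
\newcommand{\e}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cQ}{\mathcal{Q}}

\begin{document}

\title{The exponent $50/67$ for additively twisted sums on~$GL(3)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Miller proved that the coefficients $a_n$ of the $L$-function of a cusp
form on $GL(3,\Z)\backslash GL(3,\R)$ satisfy
$\sum_{n\le T}a_ne^{2\pi i n\alpha}=O_\e(T^{3/4+\e})$, uniformly in
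$\alpha\in\R$. We lower the exponent unconditionally to
$\frac{50}{67}=\frac34-\frac1{268}$. The proof combines Hecke
amplification and Voronoi summation with a large sieve inequality for
Kloosterman sums, in which the moduli are few, need not factor, and are
as large as the length of the sum.
\end{abstract}

\section{Introduction}\label{intro}

Let $a_1,a_2,\dots$ be the coefficients of the $L$-function of a cusp form
on $GL(d)$, $d\ge2$, normalized to have mean square of size one, and put
\begin{equation}
S(T,\alpha)\ =\ \sum_{n\le T}a_n\,e(n\alpha)\,,\qquad e(x)=e^{2\pi ix}.
\end{equation}
We ask how large this sum is for the worst choice of $\alpha$. By
Parseval's identity its maximum is $\gg T^{1/2}$, and the expected answer
is
\begin{equation}\label{conj}
S(T,\alpha)\ =\ O_\e(T^{1/2+\e})\qquad\text{uniformly in }\alpha\in\R\,.
\end{equation}
For $GL(2)$ this is classical. For $GL(3)$, Miller \cite{miller} obtained
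the exponent $3/4$ from the Voronoi formula of Miller and Schmid
\cite{MS}. The dependence of his bound on the form was studied by
Xiaoqing Li and Young \cite{LY} and by Xiannan Li \cite{XL}, and Qi
\cite{Qi} extended it to number fields. More is known for special
$\alpha$: Ren and Ye \cite{RY} treat certain transcendental numbers, and
J\"a\"asaari \cite{Ja} treats rationals with small prime denominator. To
our knowledge, no uniform exponent below $3/4$ has been published.

The difficulty can be seen when $\alpha=a/c$ with $c$ close to $T^{1/2}$.
Write
\begin{equation}
K(m,n;c)\ =\ c^{-1/2}\sum_{x\in(\Z/c\Z)^*}e\Big(\frac{m\bar x+nx}{c}\Big)
\end{equation}
for the normalized Kloosterman sum. Voronoi summation transforms a smoothed
$S(T,\alpha)$ into roughly
$T^{1/4}\sum_{n\le c}\overline{a_n}\,K(\pm\bar a,n;c)$, and Weil's bound
gives $T^{3/4+\e}$. As Miller observed, further progress requires
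cancellation in this dual sum. Its length is only that of the modulus,
whereas the estimates of Kowalski, Lin, Michel and Sawin \cite{KLMS} for
periodic twists on $GL(3)$ begin at length $c^{4/3}$.

Our main result is the following. As in \cite{miller}, the form need not be
spherical, self-dual or tempered.

\begin{thm}\label{main}
Let $a_{m,n}$ be the Fourier coefficients of a cusp form $\Phi$ on
$GL(3,\Z)\backslash GL(3,\R)$. For every $\e>0$,
\begin{equation}
\sum_{n\le T}a_{m,n}\,e(n\alpha)\ =\ O_{\Phi,m,\e}\big(T^{50/67+\e}\big)
\qquad\text{uniformly in }\alpha\in\R\,.
\end{equation}
\end{thm}

\noindent
In particular the period bound of \cite[Theorem 7.1]{miller} holds for these
forms with $\beta=50/67$. The dual sum also cancels, even when it is
somewhat shorter than the modulus.

\begin{cor}\label{cor}
Fix $W\in C_c^\infty(0,\infty)$. For $p$ prime, $p\nmid b$ and
$1\le N\le p^3$,
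\begin{equation}\label{corbd}
\sum_{n}a_{1,n}\,K(b,n;p)\,W(n/N)\ \ll_{\Phi,W,\e}\ N^{17/67}\,p^{99/134+\e}.
\end{equation}
This saves a power over the trivial bound when $N\ge p^{99/100+\delta}$,
$\delta>0$.
\end{cor}

The proof of Theorem~\ref{main} starts with amplification, in the sense of
Duke, Friedlander and Iwaniec \cite{DFI}. We use the version in which a
Hecke relation lengthens the sum, as in the work of Munshi \cite{Mu},
Sharma \cite{Sh}, and Lin, Michel and Sawin \cite{LMS}. It expresses
$S(T,\alpha)$ as an average of about $L^2$ sums
$S(\ell T,\frac{\alpha+b}{\ell})$, where $\ell\asymp L$ is prime and $b$
runs modulo $\ell$. The rational approximations to these $L^2$ frequencies
have only about $L$ different denominators. If the corresponding
Kloosterman sums are nearly orthogonal, the squares of all $L^2$ sums add
up to no more than Miller's bound $(LT)^{3/2+\e}$ for one of them, and we
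save $L^{1/4}$. The next theorem supplies this orthogonality for
$L=T^{1/67}$.

\begin{thm}\label{sieve}
Let $1\le L\le Q\le N$, let $\cQ$ be a set of integers in $(Q,2Q]$, and for
each $q\in\cQ$ let $b_q$ be prime to $q$. For all complex numbers $z_n$,
\begin{equation}
\sum_{q\in\cQ}\ \sum_{1\le\ell\le L}\Big|\sum_{1\le n\le N}z_nK(b_q\ell,n;q)\Big|^2
\ \ll_\e\ N\,(1+Q^\e\Delta)\sum_n|z_n|^2,
\end{equation}
where
\[
\Delta\ =\ \Big(\frac1L+\frac{L^{13/4}}{Q^{1/8}}\Big)\
\max_{q\in\cQ}\sum_{q'\in\cQ,\ q'\ne q}(q,q')\,.
\]
\end{thm}

Related bilinear forms were estimated by Aggarwal, Leung and Munshi
\cite{ALM} and by Dasgupta, Leung and Young \cite{DLY}. Like them, we begin
with duality and Poisson summation. They then exploit an average over all
moduli in a dyadic range. Our moduli are too sparse for that, so we treat
each pair $q,q'$ separately. This leads to incomplete Kloosterman sums of
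modulus $qq'$ and length $\sqrt{qq'}$, for which completion gives nothing.

If $q$ or $q'$ has a divisor of convenient size, we use Heath-Brown's
$q$-analogue of van der Corput's method \cite{HB}. The main case is that of
two primes. There we average over dilations modulo $q$ and apply Cauchy's
inequality twice. Dilates of $e(\bar x/q)$ obey exact multiplicative
relations, so this removes the modulus $q$. What is left is piecewise a
rational phase modulo $q'$, and Weil's bound applies to it. The use of
additive relations among reciprocals goes back to Karatsuba's work on
multilinear Kloosterman sums \cite{Ka}; see also Bourgain and Garaev
\cite{BG}.

We do not prove the conjecture (\ref{conj}). Nor do we reach the exponent
$2/3$, below which \cite[Theorem 1.3]{miller} would give a nontrivial bound
for the second moment of the $L$-function. By the present route $2/3$ would
require orthogonality for $L=T^{1/3}$.

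Section~\ref{voronoi} collects the automorphic input, and
Section~\ref{expsums} the estimates we need for exponential sums.
Theorem~\ref{sieve} is proved in Section~\ref{substitute},
Theorem~\ref{main} in Section~\ref{mainproof}, and Corollary~\ref{cor} in
Section~\ref{corproof}. The value of $\e>0$ may change from line to line.
Implied constants may depend on $\e$, $\Phi$ and a fixed weight $W$. We
write $\|x\|$ for the distance from $x$ to $\Z$.

\section{Hecke relations and Voronoi summation}\label{voronoi}

By linearity we may assume that $\Phi$ is a Hecke eigenform with
$a_{1,1}=1$. Then $a_{n,1}=\overline{a_{1,n}}$, and (see \cite[\S9]{Bump})
\begin{gather}
a_{m,n}\ =\ \sum_{d|(m,n)}\mu(d)\,a_{m/d,1}\,a_{1,n/d}\,,\label{hecke1}\\
a_{1,\ell n}\ =\ a_{1,\ell}\,a_{1,n}-a_{\ell,1}\,a_{1,n/\ell}+a_{1,n/\ell^2}
\qquad(\ell\text{ prime})\,,\label{hecke2}
\end{gather}
where coefficients with a nonintegral index are zero. Rankin--Selberg theory
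gives the first of the bounds
\begin{equation}\label{RS}
\sum_{n\le x}|a_{1,n}|^2\ \ll\ x\,,\qquad
\sum_{n,d\le x}\frac{|a_{n,d}|^2}{nd}\ \ll\ x^\e,
\end{equation}
and the second follows from it by (\ref{hecke1}) and Cauchy's inequality.
The prime number theorem for $\Phi\times\tilde\Phi$, which is unconditional
on $GL(3)$ (see \cite[Lemma 5.1]{LWY} and \cite{WY}), gives
\begin{equation}\label{PNT}
\sum_{L/2<\ell\le L,\ \ell\text{ prime}}|a_{1,\ell}|^2\ \asymp\ \frac{L}{\log L}
\qquad\text{for large }L\,.
\end{equation}
For a fixed $W\in C_c^\infty(0,\infty)$ put
\[
S_W(X,\theta)\ =\ \sum_{n\ge1}a_{1,n}\,e(n\theta)\,W(n/X)\,.
\]
For secondary terms we use Miller's bound \cite[Corollary 1.2]{miller},
\begin{equation}\label{millerbd}
S_W(X,\theta)\ \ll\ X^{3/4+\e}\qquad\text{uniformly in }\theta\,.
\end{equation}

We need the Voronoi formula in the following form.

\begin{thm}[{\cite[Theorem 1.18]{MS}}]\label{vor}
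There are functions $\gamma_\pm(s)$, depending only on $\Phi$, which are
holomorphic and $O_\sigma((1+|t|)^{3\sigma-3/2})$ for $s=\sigma+it$,
$\sigma\ge\frac12$, with the following property. For
$f\in C_c^\infty(0,\infty)$ set $\tilde f(s)=\int_0^\infty f(x)x^{s-1}dx$ and
\begin{equation}\label{transform}
f_\pm(x)\ =\ \frac1{2\pi i}\int_{\mathrm{Re}\,s=\sigma}
\gamma_\pm(s)\,\tilde f(1-s)\,x^{1-s}\,ds\qquad(\sigma\ge\tfrac12)\,.
\end{equation}
Then for $X>0$, $c\ge1$ and $(a,c)=1$,
\[
\sum_{n\ge1}a_{1,n}\,e\Big(\frac{na}c\Big)f\Big(\frac nX\Big)\ =\
\sum_\pm\sum_{d|c}\Big(\frac cd\Big)^{3/2}\sum_{n\ge1}\frac{a_{n,d}}n\,
K\Big(\!\pm\bar a,n;\frac cd\Big)\,f_\pm\Big(\frac{nd^2X}{c^3}\Big).
\]
\end{thm}

\noindent
This results from the formulation in \cite[\S2]{miller} on splitting $f$
into even and odd parts. The $\gamma_\pm$ are linear combinations of the two
products of three gamma factors whose holomorphy is verified there, and the
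growth estimate is Stirling's formula.

\begin{lem}\label{dual}
Let $X,Y\ge1$, $(a,c)=1$, $|\theta-a/c|\le Y/X$ and
$(cY)^3X^{\e-1}\le N\le X$. Then
\[
|S_W(X,\theta)|^2\ \ll\ 1+X^{1+\e}\sum_\pm\sum_{d|c}\int_{|t|\le YX^\e}
\Big|\sum_{n\le N/d^2}\frac{a_{n,d}}{\sqrt{nd}}\,n^{-it}
K\Big(\!\pm\bar a,n;\frac cd\Big)\Big|^2dt\,.
\]
\end{lem}

{\bf Proof:} Apply Theorem~\ref{vor} to $f(x)=W(x)e(yx)$, where
$y=X(\theta-a/c)$. Integration by parts gives
$\tilde f(1-s)\ll_{\sigma,A}(1+|t|/Y)^{-A}$ for every $A$. Hence
$f_\pm(x)\ll_\sigma Y^{5/2}(Y^3/x)^{\sigma-1}$. The terms with $nd^2>N$ have
$x>Y^3X^\e$, and taking $\sigma$ large shows that they contribute $O(1)$. In
the other terms take $\sigma=\frac12$, and note that
\[
\Big(\frac cd\Big)^{3/2}\,\frac1n\,\Big(\frac{nd^2X}{c^3}\Big)^{1/2}
\ =\ \Big(\frac X{nd}\Big)^{1/2}.
\]
The range $|t|>YX^\e$ contributes $O(1)$. On the remaining range apply
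Cauchy's inequality in $t$ and $d$. The factors $\gamma_\pm$ are bounded,
and $\int|\tilde f(\frac12-it)|^2dt\ll1$ by Plancherel's theorem. \bx

\section{Sums with rational phases}\label{expsums}

We have no control over the factorization of our moduli, so prime powers
must be allowed. We first record a form of completion.

\begin{lem}\label{complete}
Let $f_1$ have period $r$, with $|f_1|\le1$. Let $f_2$ have period $q$, with
$|\sum_{t\bmod q}f_2(t)e(mt/q)|\le H$ for all $m\in\Z$. If an interval $I$
contains at most $M$ integers, then
\[
\sum_{t\in I}f_1(t)f_2(t)\ \ll\ r^{1/2}H\,(M/q+\log2q)\,.
\]
\end{lem}

{\bf Proof:} Expand both functions in additive characters. The coefficients
of $f_1$ have $\ell^1$ norm at most $r^{1/2}$, and those of $f_2$ are at
most $H/q$. Finally,
$\sum_{m\bmod q}\min(M,\|\theta+m/q\|^{-1})\ll M+q\log2q$ for every real
$\theta$. \bx

Let $\phi$ be a quotient of integer polynomials of bounded degree. If $\phi$
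has a simple pole modulo the prime $p$, then Weil's bound states that
$\sum_{x\bmod p}e(\phi(x)/p)\ll p^{1/2}$, the poles being omitted
\cite{Bo}.

For $k\ge2$, fix a class $x_0\bmod p$ on which the denominator of $\phi$ is
a unit, and let $\Sigma$ be the sum of $e(\phi(x)/p^k)$ over the
$x\bmod p^k$ in this class. The standard stationary phase argument
\cite[\S12.3]{IK} gives:
\begin{itemize}
\item[(i)] $|\Sigma|$ is at most the number of these $x$ with
$p^{\lfloor k/2\rfloor}\mid\phi'(x)$. In particular $\Sigma=0$ unless
$p\mid\phi'(x_0)$.
\item[(ii)] If $p$ is odd and $p\nmid\phi''(x_0)$, then $|\Sigma|\le p^{k/2}$.
\item[(iii)] If $p$ is odd and $p\mid\phi''(x_0)$, then $\lfloor k/2\rfloor$
may be replaced by $\lceil k/2\rceil$ in (i).
\end{itemize}
Indeed, with $j=\lfloor k/2\rfloor$, averaging over the shifts
$x\mapsto x+p^{k-j}y$ restricts the sum to $p^j\mid\phi'(x)$. In case (ii)
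this is at most one class modulo $p^j$. For odd $k$, averaging further over
$x\mapsto x+p^jy$ introduces the mean over $y\bmod p$ of
$e\big((y\phi'(x)p^{-j}+y^2\phi''(x)/2)/p\big)$. This has absolute value
$p^{-1/2}$ in case (ii), and detects $p^{j+1}\mid\phi'(x)$ in case (iii).

\begin{lem}\label{twopoles}
For all integers $A,D,m$ and $q\ge1$,
\[
\sum_{\substack{x\bmod q\\(x(x+D),q)=1}}
e\Big(\frac{A(\bar x-\overline{x+D})+mx}{q}\Big)\ \ll\ q^{3/4+\e}(AD,q)^{1/2}.
\]
\end{lem}

{\bf Proof:} By the Chinese remainder theorem it suffices to prove the bound
$O(q^{3/4}(AD,q)^{1/2})$ for $q=p^k$. For $k=1$ it is trivial if $p\mid AD$,
and otherwise follows from Weil's bound. Let $k\ge2$. The phase $\phi$ has
derivative
\[
\phi'(x)=m-AD\,\psi(x)\,,\qquad\psi(x)=\frac{2x+D}{x^2(x+D)^2}\,.
\]
We claim that, for all $\mu$ and $i\ge0$, the $x$ with $p\nmid x(x+D)$ and
$\psi(x)\equiv\mu\pmod{p^i}$ have density $O(p^{-i/2})$.

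Let $v$ be the $p$-adic valuation, put $\kappa=v(6)$, and suppose $i\ge1$.
The solutions lie in $O(1)$ classes modulo $p^{\kappa+1}$. This is trivial
for $p\le3$, and for $p\ge5$ they are roots of a nonzero polynomial modulo
$p$ of degree at most four. Fix a solution $x_0$ in one such class, and for
$v(t)>\kappa$ write
\[
\psi(x_0+t)-\psi(x_0)=tP(t)\,,\qquad P(t)=c_1+c_2t+\cdots\in\Z_p[[t]]\,.
\]
Direct calculation gives $\psi''+3\psi'/x=6/(x(x+D)^4)$, so
$\min(v(c_1),v(c_2))\le\kappa$. Consequently either $v(P(t))\le\kappa$ for
all $t$, or $v(P(t)-P(t'))\le v(t-t')+\kappa$ for all $t,t'$. If $x_0+t$ is a
solution, then $v(t)\ge i/2$ or $v(P(t))\ge i/2$. Each of these conditions
has density at most $p^{\kappa-i/2}$, which proves the claim.

It follows that $p^j\mid\phi'(x)$ holds with density
$O(p^{-j/2}(AD,p^j)^{1/2})$. For $p=2$ the lemma now follows from (i). For
odd $p$, the classes of type (iii) contribute $O(p^{3k/4}(AD,p^k)^{1/2})$.
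Classes of type (ii) occur only if $p\nmid AD$, and then only $O(1)$ of them
satisfy $p\mid\phi'(x_0)$. They contribute $O(p^{k/2})$. \bx

\begin{lem}\label{fourpoles}
Let $q$ be odd, and let $R(t)=\sum_{i=1}^4A_i/(\xi_i+\lambda_it)$ with
integers $A_i,\xi_i,\lambda_i$ and $(\lambda_i,q)=1$. Suppose that $R$ is not
the zero rational function modulo any prime $p\mid q$. Then one can remove
from $\Z$ a bounded number of classes modulo each $p\mid q$, including those
on which a denominator vanishes, so that the remaining set $\mathcal T$
satisfies
\[
\sum_{t\bmod q,\ t\in\mathcal T}e\Big(\frac{R(t)+mt}q\Big)\ \ll\ q^{1/2+\e}
\qquad\text{for all }m\in\Z\,.
\]
\end{lem}

{\bf Proof:} Modulo $p$ the function $R$ has a simple pole, so neither
$R'+m$ nor $R''$ vanishes identically. Remove the zeros of the denominators
and of $R''$. The Chinese remainder theorem multiplies the phase by units
and reduces us to $q=p^k$. Use Weil's bound if $k=1$, and (i) and (ii) if
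$k\ge2$. \bx

\section{A substitute for factoring the modulus}\label{substitute}

In this section $Q<q,q'\le2Q$, $g=(q,q')$, $1\le L\le Q$ and
$0<\eta<1/(4Q)$. For functions $F$ modulo $q$ and $G$ modulo $q'$ define
\begin{equation}
\cC(F,G)\ =\ \sum_{\substack{x\bmod q,\ x'\bmod q'\\ \|x/q-x'/q'\|\le\eta}}F(x)\,G(x')\,.
\end{equation}
Each $x$ is paired with at most one $x'$, and conversely. We call $F$ and
$G$ \emph{admissible} if they vanish off the units, and on the units have
the form
\begin{equation}\label{admissible}
F(x)=\sum_{1\le\ell\le L}w_\ell\,e\Big(\frac{b\ell\bar x}q\Big),\qquad
G(x)=\sum_{1\le m\le L}w'_m\,e\Big(\frac{b'm\bar x}{q'}\Big),
\end{equation}
with $(b,q)=(b',q')=1$, $\sum|w_\ell|^2\le1$ and $\sum|w'_m|^2\le1$. By
orthogonality,
\begin{equation}\label{parseval}
\sum_{x\bmod q}|F(x)|^2\le q\,,\qquad\sum_{x\bmod q'}|G(x)|^2\le q'.
\end{equation}

\begin{prop}\label{corr}
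If $F$ and $G$ are admissible, then
\[
\cC(F,G)\ \ll\ g\,Q^{1+\e}\big(L^{-1}+L^{13/4}Q^{-1/8}\big)\,.
\]
\end{prop}

Since (\ref{parseval}) gives $|\cC(F,G)|\le2Q$, we may assume in the proof
that $Q$ is large and $L\ge Q^\e$. Put
\[
Z\ =\ 16L^9.
\]

We first describe the pairing. For $z\in\Z$, let $z^\sharp$ be the integer
with $|z^\sharp-zq'/q|\le\eta q'$, if there is one. It is unique because
$\eta q'<\frac12$. Set $G^*(z)=G(z^\sharp)$, or $G^*(z)=0$ if $z^\sharp$ is
undefined. Then $G^*$ has period $q$, and
\[
\cC(F,G)\ =\ \sum_{z\bmod q}F(z)\,G^*(z)\,.
\]
Choose integers $\zeta,\zeta'$ with $\zeta q'-\zeta'q=g$. The condition on
$\zeta'$ is that it lie in a certain unit class modulo $q'/g$, so we can
arrange that $(\zeta',q')=1$. The identity
\[
(z+\lambda\zeta t)\,\frac{q'}q\ =\ \lambda\zeta't+\frac{zq'}q+\frac{\lambda gt}q
\]
shows that the pairing is piecewise linear, in the following sense.
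\begin{itemize}
\item[(P)] Let $z,\lambda$ and $M\ge1$ be integers with
$|\lambda|(M-1)\le Q/g$. Then the range $0\le t<M$ splits into $O(1)$
intervals, on each of which $(z+\lambda\zeta t)^\sharp$ is either nowhere
defined or equal to $\xi+\lambda\zeta't$ for a constant integer $\xi$.
\end{itemize}
We shall use (P) together with the identity
\begin{equation}\label{shift}
\sum_{z\bmod q}\Psi(z)\ =\ \frac1M\sum_{z\bmod q}\ \sum_{0\le t<M}\Psi(z+\zeta t)\,,
\end{equation}
valid for any $\Psi$ of period $q$.

\begin{lem}\label{factorable}
Proposition~\ref{corr} holds if $q=rs$ with integers $r,s$ and $L^4\le r\le Z$.
\end{lem}

{\bf Proof:} First let $F$ and $G$ be the single exponentials
$e(b\ell\bar x/q)$ and $e(b'm\bar x/q')$. Write $q=r_0s_0$, where $s_0$ is
the largest divisor of $q$ prime to $r$. Then $s_0\mid s$. Moreover $F$ is
the product of a function of period $s_0$, bounded by $1$, and a function
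$F_0(x)=e(b_0\bar x/r_0)$ supported on $(x,r)=1$. Cauchy's inequality over
the classes modulo $s$ gives
\begin{equation}\label{vdc}
|\cC(F,G)|^2\ \le\ s\sum_{0\le j<r}\ \sum_{z\bmod q}
F_0(z)\overline{F_0(z+sj)}\ G^*(z)\overline{G^*(z+sj)}\,.
\end{equation}
The product $F_0(z)\overline{F_0(z+sj)}$ has period $r$: it equals
$e(b_0s_0j\,\overline{z(z+sj)}/r)$ when $z(z+sj)$ is prime to $r$, and is
zero otherwise.

At most $g$ values of $j$ satisfy $r\mid jq'$, and for them we bound the sum
over $z$ by $q$. For the other $j$, apply (\ref{shift}) and (P) with
$\lambda=1$ and $M=\lceil Q/g\rceil$. On each contributing interval the two
arguments of $G$ are $\xi+\zeta't$ and $\xi+D+\zeta't$, where
$|D-jq'/r|<1$. The integer $n=rD-jq'$ satisfies
\[
0<|n|<r\,,\qquad n\equiv-jq'\pmod r\,,\qquad(D,q')\mid n\,.
\]
By Lemmas \ref{complete} and \ref{twopoles}, the sum over the interval is
$O(r^{1/2}Q^{3/4+\e}(m,q')^{1/2}(n,q')^{1/2})$. Each $j$ allows at most two
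values of $n$, and each $n$ belongs to at most $g$ values of $j$. Since
$q/M\le2g$ and $\sum_{1\le n\le x}(n,q')\ll xQ^\e$, we obtain
\[
|\cC(F,G)|^2\ \ll\ g^2Q^{2+\e}\big(r^{-1}+r^{1/2}Q^{-1/4}\big)(m,q')^{1/2}.
\]
For general admissible $F$ and $G$, take square roots and sum over $\ell$
and $m$, using $\sum|w_\ell|\le L^{1/2}$ and
$\sum|w'_m|(m,q')^{1/4}\ll L^{1/2}Q^\e$. The result is
\[
\cC(F,G)\ \ll\ gQ^{1+\e}L\big(r^{-1/2}+r^{1/4}Q^{-1/8}\big),
\]
which suffices because $L^4\le r\le16L^9$. \bx

The proposition is symmetric in $q$ and $q'$, so we may now assume that $q'$
has no divisor in $[L^4,Z]$. Then
\begin{equation}\label{rough}
q'=q_1q_2\,,\qquad q_1<L^4,\qquad\text{every prime factor of $q_2$ exceeds }Z\,.
\end{equation}
Indeed, let $q_1$ be the part of $q'$ composed of primes $\le Z$. These
primes are less than $L^4$. If $q_1\ge L^4$, multiplying them together one
at a time would produce a divisor in $[L^4,L^8]$.

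Let $\cU$ be the set of primes in $(L^2,2L^2]$ that do not divide $q$. Its
cardinality $U$ satisfies $U\gg L^2/\log L$. For distinct $u_1,u_2\in\cU$,
reduction modulo $u_1$ and $u_2$ proves the following.
\begin{itemize}
\item[(I)] The map $(\ell_1,\ell_2)\mapsto\ell_1u_2-\ell_2u_1$ is injective
for $1\le\ell_1,\ell_2\le L$. Its values are prime to $u_1u_2$, hence
nonzero, and have absolute value at most $2L^3$.
\end{itemize}
The next lemma estimates the mean square that will remain once $F$ has been
eliminated.

\begin{lem}\label{fourth}
Assume (\ref{rough}), and let $G$ be admissible. For distinct
$u_1,u_2\in\cU$ let $\beta_{u_1,u_2}(k)$ be supported on the integers
$|k|\le2L^3$ prime to $qu_1u_2$, with $\sum_k|\beta_{u_1,u_2}(k)|^2\le1$ and
$\sum_k|\beta_{u_1,u_2}(k)|\le L$. With inverses taken modulo $q$, put
\[
\Gamma(z)\ =\ \sum_{u_1\ne u_2}\sum_k\beta_{u_1,u_2}(k)\,
G^*(k\bar u_2z)\,\overline{G^*(k\bar u_1z)}\,.
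\]
Then
\begin{equation}\label{fourthbd}
\sum_{z\bmod q}|\Gamma(z)|^2\ \ll\ Q^{1+\e}\,U^4\big(L^{-4}+gL^{13}Q^{-1/2}\big)\,.
\end{equation}
\end{lem}

{\bf Proof:} Open the square, calling the second set of variables
$u_3,u_4,k'$, and replace $z$ by $u_1u_2u_3u_4z$. The four arguments of
$G^*$ become $\lambda_iz$, where
\[
\lambda_1=ku_1u_3u_4\,,\quad\lambda_2=ku_2u_3u_4\,,\quad
\lambda_3=k'u_1u_2u_3\,,\quad\lambda_4=k'u_1u_2u_4\,.
\]
Note that $0<|\lambda_i|\le Z$. Expand the four copies of $G$ by
(\ref{admissible}), with frequencies $m_1,\dots,m_4$. Each choice of
$u_i,k,k',m_i$ then contributes a coefficient of absolute value
\begin{equation}\label{weight}
|\beta_{u_1,u_2}(k)\,\beta_{u_3,u_4}(k')\,w'_{m_1}w'_{m_2}w'_{m_3}w'_{m_4}|
\end{equation}
times the sum over $z\bmod q$ of
\[
E(z)\ =\ e\Big(\frac{b'(m_1\bar x_1-m_2\bar x_2-m_3\bar x_3+m_4\bar x_4)}{q'}\Big),
\qquad x_i=(\lambda_iz)^\sharp.
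\]
Here $E(z)=0$ unless all the $x_i$ are defined and prime to $q'$. Whenever
they are all defined, put
\[
R_z(t)\ =\ \frac{m_1}{x_1+\lambda_1t}-\frac{m_2}{x_2+\lambda_2t}
-\frac{m_3}{x_3+\lambda_3t}+\frac{m_4}{x_4+\lambda_4t}\ \in\ \Q(t)\,,
\]
and call $z$ \emph{degenerate} if $R_z=0$. This depends only on $z\bmod q$,
since $R_{z+q}(t)=R_z(t+q')$. After multiplication by $kk'u_1u_2u_3u_4$, the
residues of the four terms of $R_z$ are
\begin{equation}\label{residues}
m_1k'u_2\,,\qquad-m_2k'u_1\,,\qquad-m_3ku_4\,,\qquad m_4ku_3\,.
\end{equation}

\emph{Nondegenerate terms.} Suppose that $R_z\ne0$, and let $p\mid q_2$, so
that $p>Z$. From $|x_i-\lambda_izq'/q|<\frac12$ we get
$|x_i\lambda_j-x_j\lambda_i|\le Z$. Thus distinct points among the
$-x_i/\lambda_i$ remain distinct modulo $p$. Any subsum of (\ref{residues})
has absolute value at most $16L^6\le Z$, so nonzero residues remain nonzero
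modulo $p$. Therefore $R_z$ does not vanish identically modulo $p$.

Apply (\ref{shift}) with $M=\lceil Q/(gZ)\rceil$ to the restriction of $E$
to the nondegenerate $z$. By (P), the inner sum splits into $O(1)$ intervals
on which the $x_i$ have the form $\xi_i+\lambda_i\zeta't$. Along such an
interval the functions $R_{z+\zeta t}$ are translates of each other, so its
points are all degenerate or all nondegenerate. In the second case the
summand is a function of period $q_1$, bounded by $1$, times an exponential
modulo $q_2$ to which Lemma~\ref{fourpoles} applies. The
$t\notin\mathcal T$ contribute $O(Q^\e(1+M/Z))$. Since $M\ll q_2$,
Lemma~\ref{complete} bounds the rest by $O(Q^{1/2+\e})$. Hence
\[
\sum_{z\text{ nondegenerate}}E(z)\ \ll\ Q^\e\big(gZQ^{1/2}+Q/Z\big)\,.
\]
The coefficients (\ref{weight}) sum to at most $U^4L^4$, so these terms
satisfy (\ref{fourthbd}).

\emph{Degenerate terms.} Fix $u_1,\dots,u_4$. If a degenerate $z$ exists,
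the numbers (\ref{residues}) sum to zero, that is,
\begin{equation}\label{resonance}
k'\kappa=k\kappa',\qquad\kappa=m_1u_2-m_2u_1\,,\quad\kappa'=m_3u_4-m_4u_3\,.
\end{equation}
By (I) and the divisor bound, either of the triples $(k',m_1,m_2)$ and
$(k,m_3,m_4)$ determines the other up to $O(Q^\e)$ choices. The coefficient
(\ref{weight}) is at most
\[
|\beta_{u_3,u_4}(k')w'_{m_1}w'_{m_2}|^2+|\beta_{u_1,u_2}(k)w'_{m_3}w'_{m_4}|^2,
\]
so its sum over the solutions of (\ref{resonance}) is $O(Q^\e)$. In
particular the quadruples with $\{u_1,u_2\}=\{u_3,u_4\}$ contribute
$O(U^2Q^{1+\e})$, which is acceptable. For the other quadruples it suffices
to show that there are $O(g+QL^{-4})$ degenerate $z$ for each choice of
$k,k',m_i$.

Let $\{u_1,u_2\}\ne\{u_3,u_4\}$, and let $z$ be degenerate. Either the four
terms of $R_z$ have the same pole, or they cancel in pairs. The first term
cannot cancel the second, because $\kappa\ne0$. If the first two cancel the
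last two, then
\[
\{m_1|k'|u_2,\ m_2|k'|u_1\}\ =\ \{m_3|k|u_4,\ m_4|k|u_3\}\,.
\]
As $km_3m_4$ is prime to $u_1u_2$, this forces $\{u_1,u_2\}=\{u_3,u_4\}$,
which we have excluded. So $x_i/\lambda_i$ is independent of $i$. Put
\[
\delta\ =\ \gcd(\lambda_1,\lambda_2,\lambda_3,\lambda_4)\ =\ \gcd(ku_3u_4,\,k'u_1u_2)\,.
\]
Then $\delta x_1/\lambda_1$ is an integer, and therefore
$\|\delta zq'/q\|\le\delta/|\lambda_1|$. One of $u_3,u_4$ lies outside
$\{u_1,u_2\}$; call it $u$. It does not divide $k'u_1u_2$, so
$u\delta\mid ku_3u_4$ and $|\lambda_1|\ge u_1u\delta>L^4\delta$. We conclude
that
\[
\|\delta zq'/q\|\ \le\ L^{-4}.
\]
Since $(\delta,q)=1$, the residue $\delta zq'\bmod q$ takes each multiple of
$g$ exactly $g$ times. The last inequality therefore has $O(g+QL^{-4})$
solutions $z\bmod q$. \bx

{\bf Proof of Proposition~\ref{corr}:} By Lemma~\ref{factorable} we may
assume (\ref{rough}). With $q,q',\eta,L$ fixed, let $\rho\le2$ be the
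supremum of $|\cC(F,G)|/Q$ over all admissible $F$ and $G$, including all
choices of $b$ and $b'$. In bounding $\rho$ we may suppose that
$\sum|w_\ell|^2=\sum|w'_m|^2=1$.

Multiplication by $u\in\cU$ permutes the residues modulo $q$. Averaging over
$u$ and applying Cauchy's inequality, we find
\begin{equation}\label{first}
|\cC(F,G)|^2\ \le\ \frac q{U^2}\sum_{y\bmod q}\Big|\sum_{u\in\cU}F(uy)G^*(uy)\Big|^2
\ =\ \frac qU\,\cC(|F|^2,|G|^2)+\frac q{U^2}\,\mathcal O\,,
\end{equation}
where $\mathcal O$ is the sum of the terms with $u_1\ne u_2$ in the expanded
square.

The diagonal term is controlled by $\rho$ itself. On the units we have
$|F|^2-1=F_1+\overline{F_1}$, where $F_1$ has the shape (\ref{admissible})
with coefficients bounded by $1$. Thus $L^{-1/2}F_1$ is admissible, and so
is its conjugate (replace $b$ by $-b$). The same applies to $G$. From
\[
|F|^2|G|^2\ \le\ (|F|^2-1)(|G|^2-1)+|F|^2+|G|^2
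\]
and (\ref{parseval}) we deduce that
\begin{equation}\label{diag}
\cC(|F|^2,|G|^2)\ \le\ 4Q\,(L\rho+1)\,.
\end{equation}

In $\mathcal O$ only units $y$ contribute, and
\[
F(u_1y)\overline{F(u_2y)}\ =\ \sum_{\ell_1,\ell_2}w_{\ell_1}\overline{w_{\ell_2}}\
e\Big(\frac{bh\,\overline{u_1u_2y}}q\Big),\qquad h=\ell_1u_2-\ell_2u_1\,.
\]
Write $h=h_0k$, where $h_0>0$ is composed of primes dividing $q$ and
$(k,q)=1$. The number of possible $h_0$ is at most
$(2L^3)^\e\prod_{p|q}(1-p^{-\e})^{-1}$, hence $O(Q^\e)$. Fix $h_0$. Set
$\beta_{u_1,u_2}(k)=w_{\ell_1}\overline{w_{\ell_2}}$ if $(k,q)=1$ and
$h_0k=\ell_1u_2-\ell_2u_1$, and set it to zero for all other $k$. By (I)
this is well defined and satisfies the hypotheses of Lemma~\ref{fourth}.

In each term substitute $y=k\bar u_1\bar u_2z$. All the exponentials modulo
$q$ then coincide, and the contribution of $h_0$ to $\mathcal O$ becomes
\[
\sum_{z\in(\Z/q\Z)^*}e\Big(\frac{bh_0\bar z}q\Big)\,\Gamma(z)\,.
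\]
Cauchy's inequality and Lemma~\ref{fourth} now give
\[
\mathcal O\ \ll\ Q^{1+\e}U^2\big(L^{-2}+g^{1/2}L^{13/2}Q^{-1/4}\big)\,.
\]
Inserting this and (\ref{diag}) into (\ref{first}), and taking the supremum,
we obtain
\[
\rho^2\ \ll\ Q^\e\big(L^{-1}\rho+L^{-2}+g^{1/2}L^{13/2}Q^{-1/4}\big)\,.
\]
Hence $\rho\ll Q^\e(L^{-1}+g^{1/4}L^{13/4}Q^{-1/8})$. \bx

{\bf Proof of Theorem~\ref{sieve}:} After tripling $N$ we may assume
$N>2Q$. By duality it suffices to prove, for arbitrary $w_{q,\ell}$, that
\begin{equation}\label{dualsieve}
\sum_{1\le n\le N}\Big|\sum_{q\in\cQ}q^{-1/2}\sum_{x\bmod q}F_q(x)\,e\Big(\frac{nx}q\Big)\Big|^2
\ \ll\ N(1+Q^\e\Delta)\sum_{q\in\cQ}\omega_q^2\,.
\end{equation}
Here $F_q(x)=\sum_\ell w_{q,\ell}\,e(b_q\ell\bar x/q)$ on the units,
$F_q=0$ elsewhere, and $\omega_q=(\sum_\ell|w_{q,\ell}|^2)^{1/2}$. Insert
the weight $\phi(n/2N)$, where $\phi(x)=(\sin\pi x)^2/(\pi x)^2$, and extend
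the sum to all $n\in\Z$. Poisson summation gives
\[
\sum_{n\in\Z}\phi\Big(\frac n{2N}\Big)e(n\theta)\ =\ 2N\max(0,\,1-2N\|\theta\|)
\ =\ 4N^2\int_0^{1/(2N)}\mathbf 1_{\|\theta\|\le\eta}\,d\eta\,.
\]
The left side of (\ref{dualsieve}) is therefore
\[
\ll\ \frac NQ\ \sup_{0<\eta\le1/(2N)}\ \sum_{q,q'\in\cQ}|\cC(F_q,\overline{F_{q'}})|\,.
\]
For $q=q'$ the summand is at most $2Q\omega_q^2$, by (\ref{parseval}). For
$q\ne q'$ apply Proposition~\ref{corr} after normalizing, and use
$\omega_q\omega_{q'}\le\omega_q^2+\omega_{q'}^2$. \bx

\section{Proof of Theorem~\ref{main}}\label{mainproof}

Let $T$ be large, and put
\begin{equation}\label{params}
L=T^{1/67},\qquad C=(LT)^{1/2}=L^{34},\qquad\text{so that}\quad C^{3/2}/L=T^{50/67}.
\end{equation}
We first estimate the smoothed sum.

\begin{prop}\label{smooth}
We have $S_W(T,\alpha)\ll C^{3/2+\e}/L$, uniformly in $\alpha$.
\end{prop}

{\bf Proof:} Suppose first that there are integers $a,c$ with
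\begin{equation}\label{major}
1\le c\le2C/L\,,\qquad|c\alpha-a|\le1/C\,.
\end{equation}
We may take them coprime. Apply Lemma~\ref{dual} with $X=T$, $Y=2C/(cL)$ and
$N=8CL^{-2}T^\e$. Weil's bound $K(\pm\bar a,n;c/d)\ll c^\e$, the mean value
theorem for Dirichlet polynomials and (\ref{RS}) give
\[
|S_W(T,\alpha)|^2\ \ll\ T^{1+\e}(Y+N)\ \ll\ C^{3+\e}/L^2,
\]
as required. From now on we assume that (\ref{major}) has no solution.

\emph{Amplification.} For $\ell$ prime, orthogonality and (\ref{hecke2})
give
\begin{align*}
\frac1\ell\sum_{0\le b<\ell}S_W\Big(\ell T,\frac{\alpha+b}\ell\Big)
\ &=\ \sum_na_{1,\ell n}\,e(n\alpha)\,W(n/T)\\
&=\ a_{1,\ell}S_W(T,\alpha)-a_{\ell,1}S_W(T/\ell,\ell\alpha)+S_W(T/\ell^2,\ell^2\alpha)\,.
\end{align*}
Multiply by $\overline{a_{1,\ell}}$ and sum over the primes
$L/2<\ell\le L$. By (\ref{PNT}) and (\ref{millerbd}),
\begin{equation}\label{amplified}
S_W(T,\alpha)\ \ll\ T^\e\big(L^{-2}\,\mathcal S+(T/L)^{3/4}\big)\,,\qquad
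\mathcal S=\sum_{\ell,b}|a_{1,\ell}|\,\Big|S_W\Big(\ell T,\frac{\alpha+b}\ell\Big)\Big|\,.
\end{equation}
Since $(T/L)^{3/4}<T^{50/67}$, it remains to show that
$\mathcal S\ll LC^{3/2+\e}$.

\emph{Rational approximation.} For each pair $(\ell,b)$, use Dirichlet's
theorem to choose a reduced fraction $a^*/c$ with
\[
1\le c\le C\,,\qquad\Big|\frac{\alpha+b}\ell-\frac{a^*}c\Big|\le\frac1{cC}\,.
\]
Put $a=\ell a^*-bc$, so that $|c\alpha-a|\le\ell/C$. If $\ell\mid c$, then
$a/\ell$ and $c/\ell$ would solve (\ref{major}). Hence $\ell\nmid c$, and
\begin{equation}\label{inverse}
(a,c)=1\,,\qquad\overline{a^*}\equiv\ell\bar a\pmod c\,,\qquad
b\equiv-a\bar c\pmod\ell\,.
\end{equation}
In particular the pair $(\ell,b)$ is determined by $\ell$ and $a/c$.

Split the pairs into $O(\log T)$ ranges $Q<c\le2Q$ with $Q\le C/2$, and let
$\mathcal S_Q$ be the corresponding part of $\mathcal S$. Put
\[
Y=C/Q\,,\qquad V=L/Y\,,
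\]
and let $\cV$ be the set of reduced fractions $a/c$ with $Q<c\le2Q$ and
$|c\alpha-a|\le L/C$. These lie within $L/(CQ)$ of $\alpha$. Those whose
denominators are divisible by a given integer $k$ are spaced at least
$k/(4Q^2)$ apart. Therefore
\begin{equation}\label{count}
\#\{a/c\in\cV:\ k\mid c\}\ \le\ 1+8V/k\,.
\end{equation}
If $V\le1$, then $\cV$ has $O(1)$ elements, and (\ref{millerbd}) and
(\ref{RS}) already give $\mathcal S_Q\ll LC^{3/2+\e}$.

Suppose then that $V>1$, that is, $Q>C/L$. Distinct elements of $\cV$ satisfy
\[
(c,c')\ \le\ |ac'-a'c|\ \le\ (c+c')L/C\ \le\ 4V\,.
\]
As $4V<Q$, they have distinct denominators. By (\ref{count}), for each
$a/c\in\cV$,
\begin{equation}\label{gcdsum}
\sum_{a'/c'\in\cV,\ c'\ne c}(c,c')\ \le\ \sum_{k|c,\ k\le4V}k\,(1+8V/k)\ \ll\ VC^\e.
\end{equation}

\emph{The large sieve.} Apply Lemma~\ref{dual} to each term of
$\mathcal S_Q$, with the fraction $a^*/c$, with $X=\ell T\in(C^2/2,C^2]$,
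and with $Y$ as above. Since $(cY)^3/X\le16C$, we may take
$N=16C^{1+2\e}$ for all terms. By (\ref{inverse}), the sum of
$|S_W(\ell T,\frac{\alpha+b}\ell)|^2$ over these terms is
\begin{equation}\label{meansquare}
\ll\ L^2+C^{2+\e}\sum_\pm\sum_{d\le\sqrt N}\int_{|t|\le YC^{2\e}}
\sum_{\substack{a/c\in\cV\\d|c}}\ \sum_{\ell\le L}
\Big|\sum_{n\le N/d^2}\frac{a_{n,d}}{\sqrt{nd}}\,n^{-it}
K\Big(\!\pm\bar a\ell,n;\frac cd\Big)\Big|^2dt\,.
\end{equation}
For each $d$, $t$ and sign, apply Theorem~\ref{sieve} to the moduli
$c/d\in(Q/d,2Q/d]$, extending the coefficients by zero to $n\le N$. Its
hypothesis $L\le Q/d\le N$ holds for small $\e$, because $Q>L^{33}$ and
$d\le\sqrt N$. By (\ref{params}) and (\ref{gcdsum}),
\[
\Delta\ \ll\ \Big(\frac1L+\frac{L^{13/4}(Yd)^{1/8}}{C^{1/8}}\Big)\frac{VC^\e}d
\ \ll\ \frac{(Yd)^{1/8}}L\cdot\frac{LC^\e}{Yd}\ \le\ C^\e.
\]
Using (\ref{RS}) for the sum over $n$ and $d$, we find that
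(\ref{meansquare}) is $O(YC^{3+\e})$. By (\ref{count}) and (\ref{RS}), the
sum of $|a_{1,\ell}|^2$ over the same pairs $(\ell,b)$ is $O(VL)$. Cauchy's
inequality now gives
\[
\mathcal S_Q\ \ll\ (VL\cdot YC^{3+\e})^{1/2}\ \ll\ LC^{3/2+\e},
\]
and summing over $Q$ completes the proof. \bx

{\bf Proof of Theorem~\ref{main}:} We remove the weight by convolution with
a Dirichlet kernel, as in \cite[\S5]{miller}. Choose $W$ equal to $1$ on
$[1,2]$. For any interval $I\subset[T,2T]$,
\[
\sum_{n\in I}a_{1,n}\,e(n\alpha)\ =\ \int_0^1S_W(T,\alpha+\theta)\sum_{n\in I}e(-n\theta)\,d\theta\,.
\]
The inner sum on the right has $L^1$ norm $O(\log T)$, so
Proposition~\ref{smooth} bounds the left side by $O(T^{50/67+\e})$. Summing
over dyadic intervals proves the theorem for $m=1$. For general $m$,
(\ref{hecke1}) gives
\[
\sum_{n\le T}a_{m,n}\,e(n\alpha)\ =\ \sum_{d|m}\mu(d)\,a_{m/d,1}\sum_{n\le T/d}a_{1,n}\,e(nd\alpha)\,,
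\]
and the case $m=1$ applies to each inner sum. \bx

\section{Proof of Corollary~\ref{cor}}\label{corproof}

The left side of (\ref{corbd}) equals
$p^{-1/2}\sum_xe(b\bar x/p)\,S_W(N,x/p)$, where $x$ runs over the units
modulo $p$. Apply Theorem~\ref{vor} and the identity
\[
\sum_xe(b\bar x/p)\,K(\pm\bar x,n;p)\ =\ p^{-1/2}\big(p\,e(\mp n\bar b/p)+1\big)\,.
\]
With $T=p^3/N$, the divisors $d=1$ and $d=p$ together contribute
\[
p^{1/2}\sum_\pm\sum_{n\ge1}\frac{a_{n,1}}n\big(p\,e(\mp n\bar b/p)+1\big)W_\pm\Big(\frac nT\Big)
\ -\ p^{-1/2}\sum_\pm\sum_{n\ge1}\frac{a_{n,p}}n\,W_\pm\Big(\frac{nN}p\Big).
\]
By (\ref{transform}), both $W_\pm(x)$ and $xW_\pm'(x)$ are
$O_A(x^{1/2}(1+x)^{-A})$ for every $A$. The second term is thus $O(p^\e)$,
by (\ref{hecke1}) and (\ref{RS}). Since $a_{n,1}=\overline{a_{1,n}}$,
Theorem~\ref{main} and partial summation bound the first term by
\[
O\big(p^{3/2}\,T^{-17/67+\e}\big)\ =\ O\big(N^{17/67}p^{99/134+\e}\big).
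\]
This proves (\ref{corbd}). \bx

\end{document}
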